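\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}_g}
\newcommand{\eps}{\epsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\Prob}{\operatorname{Prob}_{\rm WP}^g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arcsinh}{arcsinh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{def*}{Definition}

\begin{document}

\title[First eigenvalues of random surfaces]{First eigenvalues of random hyperbolic surfaces exceed $\frac14-g^{-\frac29+\epsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
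We prove that a Weil--Petersson random closed hyperbolic surface of genus $g$ has a non-zero Laplace eigenvalue below $\frac14-\eps$ with probability at most $C\eps^{-9/2}g^{-1}$, where $C$ is universal. Hence, for every $\eps>0$, the first eigenvalue exceeds $\frac14-g^{-2/9+\eps}$ with probability tending to one. The best previous bound was $\frac14-O(g^{-c})$ with an unspecified $c>0$. We also prove that the expected number of eigenvalues below $\frac14$ is $O(\sqrt g)$.
\end{abstract}

\maketitle

\section{Introduction}

Write $0=\lambda_0(X)<\lambda_1(X)\le\cdots$ for the Laplace eigenvalues of a closed hyperbolic surface $X$ of genus $g\geq2$. As $g\to\infty$ one has $\lambda_1(X)\le\frac14+o(1)$ uniformly in $X$ \cite{Hub74,Che75}. This paper asks how close to $\frac14$ the first eigenvalue comes when $X$ is drawn from the Weil--Petersson probability measure $\Prob$ on the moduli space $\M_g$. Mirzakhani \cite{Mir13} found a positive lower bound which holds with probability tending to one. Wu--Xue \cite{WX22} and Lipnowski--Wright \cite{LW24} raised it to $\frac3{16}-\eps$, and Anantharaman--Monk raised it to $\frac29-\eps$ and then to $\frac14-\eps$ \cite{AM23,AM25}. The strongest result so far is due to Hide, Macera and Thomas \cite{HMT25}: for some $c>0$,
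\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \lambda_1(X)\ge\tfrac14-O(g^{-c})\right)=1.\]
They note that $c$ could in principle be computed, but give no value. They expect the optimal exponent to be $\frac23$.

Our main theorem shows that every $c<\frac29$ is admissible. We write $\E$ for the expectation with respect to $\Prob$.

\begin{theorem}\label{main}
There is a universal constant $C>0$ such that for all $g\ge2$ and $0<\eps<\frac14$,
\[\Prob\left(\lambda_1(X)\le\tfrac14-\eps\right)\le\E\,\#\left\{j\ge1;\ \lambda_j(X)\le\tfrac14-\eps\right\}\le\frac{C}{\eps^{9/2}\,g}.\]
In particular, for any function $\xi(g)\to\infty$,
\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \lambda_1(X)>\frac14-\frac{\xi(g)}{g^{2/9}}\right)=1.\]
\end{theorem}

\noindent We do not reach the conjectured exponent $\frac23$.

\begin{rem*}
\begin{enumerate}
\item For fixed $\eps$, a bound of order $1/g$ already follows from the method of \cite{HMT25}. The new content of Theorem \ref{main} is the dependence on $\eps$.
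\item Like \cite{HMT25}, we use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH}. For random regular graphs this method gave the exponent $\frac18$, later improved to $\frac16$ in \cite{CGvH}. The optimal exponent $\frac23$ for graphs was reached by other means in \cite{HMY24}. In our proof, a new volume expansion gives $\frac16$, and a bootstrap at the spectral edge improves this to $\frac29$.
\item The number $\frac29$ is unrelated to the gap $\frac29-\eps$ mentioned above.
\end{enumerate}
\end{rem*}

\subsection*{Recent related works}
Surfaces of large genus with $\lambda_1\to\frac14$ were first constructed by Hide and Magee \cite{HM23}. Magee, Puder and van Handel \cite{MPvH25} extended the polynomial method to random covers of closed surfaces, and Kim and Tao \cite{KT26} obtained polynomial bounds for eigenvalues and eigenfunctions in that model. Weil--Petersson surfaces with $n=o(\sqrt g)$ cusps are treated by Huang \cite{Hua26} and by He, Hide, Macera, Thomas, Wu and Zhang \cite{HHMTWZ26}. The latter bound the expected number of eigenvalues in $(0,\frac14-\eps]$ by $C(n+1)^2\eps^{-m}g^{-1}$, again with an unspecified exponent $m$.

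\medskip
The bootstrap also controls the number of eigenvalues near $\frac14$.

\begin{theorem}\label{main-2}
There is a universal constant $C>0$ such that for all $g\ge2$ and $0\le\delta\le1$,
\[\E\,\#\left\{j\ge0;\ \lambda_j(X)\le\tfrac14+\delta\right\}\le C\left(g\,\delta^{3/2}+\sqrt g\right).\]
\end{theorem}

\begin{rem*}
The term $g\delta^{3/2}$ is the order predicted by the Plancherel measure of the hyperbolic plane. For $\delta=0$, the bound $O(\sqrt g)$ may be compared with Monk's bound $O(g(\log g)^{-3/4})$, which holds with high probability \cite{Mon22}.
\end{rem*}

\subsection*{Strategy of the proof of Theorem \ref{main}}
Put $s=g-1$ and $\Tr_X\psi=\sum_{j\geq0}\psi(\sqrt{\lambda_j(X)})$. If $\psi$ is even and of exponential type $L$, Selberg's trace formula involves only geodesics of length at most $L$. We write it as
\[\Tr_X\psi=\underbrace{s\,\nu_0(\psi)}_{\rm I}+{\rm II}+{\rm III}+{\rm IV}.\]
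Term II comes from the simple non-separating geodesics. Term III comes from the other geodesics whose complement has a component of nearly full area, and Term IV collects the rest. As in \cite{MP19,NWX23,WX22,AM23}, the geodesics are sorted by the subsurfaces they fill.

The first step (Theorem \ref{poly}) shows that $\E[{\rm II}+{\rm III}+{\rm IV}]$ is a polynomial in $1/s$ of degree $O(L)$, up to a negligible error, as soon as $g\ge CL$. The corresponding statement in \cite{HMT25} requires $g\geq CL^C$.

The second step follows the scheme of \cite{CGTvH,MPvH25,HMT25}. A bound for a polynomial at the points $1/s$ gives a bound for its derivatives at $0$. The trivial estimate $\E\Tr_X\psi=O(g)$ leads to
\[\E\Tr_X\psi=s\,\nu_0(\psi)+\nu_1(\psi)+O(L^6/s),\]
where $\nu_1(\psi)$ is explicit and accounts for the eigenvalue $0$.

The third step improves the trivial estimate. We show that only the genera $g\asymp L^3$ matter in the second step, and that our test functions see only the eigenvalues below $\frac14+O(1/L)$. The expansion above bounds the number of these eigenvalues, and this bound can be fed back into the second step. Closing the loop gives Theorem \ref{main-2} and replaces $L^6$ by $L^{9/2}$. Theorem \ref{main} then follows by decomposing a cut-off function into pieces of type $L=2^i/\eps$.

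The first step rests on the following expansion, proved in Section \ref{sec-key}. Here $V_{g,n}(x)$ is the Weil--Petersson volume with boundary lengths $x=(x_1,\dots,x_n)$, and
\[M=2g-2,\qquad t=\frac1{4\pi^2M}=\frac1{8\pi^2s},\qquad |x|=x_1+\dots+x_n.\]

\begin{theorem}[\bf Key Expansion]\label{key}
There is a universal constant $A\ge1000$ with the following property. Let $K\ge10$ and $j,n\ge0$ be integers with $j+n\le K$. Then there is a continuous function $v_{j,n}(z,x)$ on $\{z\in\C;\ |z|<\frac1{AK}\}\times\R_{\ge0}^n$, holomorphic in $z$ and depending on $K$ but not on $g$, such that
\[v_{j,n}(0,x)=\prod_{i=1}^n\frac{\sinh(x_i/2)}{x_i/2},\qquad |v_{j,n}(z,x)|\le A\,2^{j+n}e^{|x|},\]
and for all $g\ge AK$,
\[\left|t^{\,n-2j}\,\frac{V_{g-j,n}(x)}{V_g}-v_{j,n}(t,x)\right|\le A\,t\,e^{-K/3}\,2^{j+n}e^{|x|}.\]
\end{theorem}

\begin{rem*}
The point is that $K$ may be proportional to $g$. Expansions to fixed order were obtained in \cite{MZ15,AM22} and refined in \cite{Gui26}. Those of \cite{HMT25} have remainder of size $(Ck)^{Ck}g^{-k-1}$ at order $k$, for $g\geq (Ck)^C$. For the cusped volumes $V_{g,n}$, Wang et al.\ \cite{W+26} recently obtained single-factorial remainders up to an order proportional to $g$, by a different method. We also need up to $K$ boundary components of unrestricted lengths. Our proof starts from the recursions used in \cite{Mir13,MZ15}, and takes differences in the exponents as in \cite{MZ15,AM22}. It replaces the induction on the order of the expansion by a single linear fixed point equation.
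\end{rem*}

\subsection*{Notations}
The letters $C,c$ denote positive universal constants which may change from line to line. We write $f\prec h$ for $f\le Ch$, and $f\asymp h$ if also $h\prec f$. The symbols $s,M,t$ always have the meaning above.

\subsection*{Plan of the paper}
Sections \ref{sec-pre}, \ref{sec-vol} and \ref{sec-trace} collect background and elementary lemmas. Section \ref{sec-geo} averages Terms II--IV, assuming Theorem \ref{key}. Theorems \ref{main} and \ref{main-2} are proved in Section \ref{sec-main}, and Theorem \ref{key} in Section \ref{sec-key}.

\section{Preliminaries}\label{sec-pre}

\subsection{Moduli spaces}
Let $S_{g,n}$ be the compact oriented surface of genus $g$ with $n$ boundary components. We call $|\chi(S_{g,n})|=2g-2+n$ its \emph{complexity}. Let $\M_{g,n}(x)$ be the moduli space of hyperbolic structures on $S_{g,n}$ with labelled geodesic boundaries of lengths $x$, and let $V_{g,n}(x)$ be its Weil--Petersson volume. Put $V_{g,n}=V_{g,n}(0)$ and $V_g=V_{g,0}$. All integrals over moduli spaces are orbifold integrals, so that $V_{1,1}(x)=(x^2+4\pi^2)/48$.

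\subsection{Mirzakhani's integration formula}
We need two forms of this formula; see \cite[Section 7]{Mir07a}, and \cite[Theorem 5.7]{AM23} for integrands depending on the geometry of a subsurface. For $x\in\R_{\geq0}^k$, write $x\cdot dx=x_1\cdots x_k\,dx_1\cdots dx_k$.

\begin{theorem}[Mirzakhani]\label{int}
The following hold for Borel integrands which are non-negative, or for which the right side converges absolutely.
\begin{enumerate}
\item Let $\Gamma$ be a multicurve with $k$ components which cuts $S_{g,0}$ into pieces $S_{g_i,n_i}$. Then
\[\int_{\M_g}\sum_{\Gamma'}f(\ell_{\Gamma'}(X))\,dX=c_\Gamma\int_{\R_{\ge0}^k}f(|x|)\prod_iV_{g_i,n_i}(x^{(i)})\,x\cdot dx.\]
Here $\Gamma'$ runs over the mapping class group orbit of $\Gamma$, $\ell_{\Gamma'}$ is the total length, $x^{(i)}$ lists the boundary lengths of the $i$-th piece, and $0<c_\Gamma\le1$. For one non-separating curve and $g\ge3$ one has $c_\Gamma=\frac12$.
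\item Let $n\ge1$, $2h-2+n\ge1$ and $g-h-n+1\ge3$. Let $\Phi$ be an isometry invariant of hyperbolic surfaces homeomorphic to $S_{h,n}$. Then
\[\int_{\M_g}\sum_{Y\subset X}\Phi(Y)\,dX=\frac1{n!}\int_{\R_{\ge0}^n}\Big(\int_{\M_{h,n}(x)}\Phi(Y)\,dY\Big)V_{g-h-n+1,n}(x)\,x\cdot dx,\]
where $Y\cong S_{h,n}$ runs over the embedded subsurfaces of $X$ with geodesic boundary and connected complement.
\end{enumerate}
\end{theorem}

We shall also use the elementary bound
\begin{equation}\label{simplex}
\int_{x\in\R^k_{\ge0},\ |x|\le2L}x\cdot dx=\frac{(2L)^{2k}}{(2k)!}\le e^{2L}.
\end{equation}

\subsection{Closed geodesics}
Closed geodesics are unoriented, and $\mathcal P(X)$ is the set of primitive ones. Let $\gamma\in\mathcal P(X)$ be non-simple. Take a regular neighborhood of $\gamma$, add the complementary discs, and straighten the boundary. The result is a connected surface $X(\gamma)\supset\gamma$ with geodesic boundary. Its interior embeds in $X$, although two of its boundary curves may be the same geodesic of $X$. By \cite{NWX23} (see also \cite[Section 3]{WX22}), it has area at most $4\ell_\gamma$ and boundary length at most $2\ell_\gamma$.

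Let $\Gamma(\gamma)$ be the multicurve in $X$ formed by the boundary geodesics of $X(\gamma)$. For simple $\gamma$ put $\Gamma(\gamma)=\{\gamma\}$. By Gauss--Bonnet,
\begin{equation}\label{fill}
\ell_{\Gamma(\gamma)}\le2\ell_\gamma,\qquad\text{and}\qquad1\le|\chi(X(\gamma))|\le\ell_\gamma\ \text{ if $\gamma$ is non-simple}.
\end{equation}
If $\gamma$ lies in a compact subsurface $Y$ with geodesic boundary, the whole construction takes place in $Y$. So $\Gamma(\gamma)\subset Y$, and it depends only on the pair $(Y,\gamma)$.

\begin{lemma}\label{count}
A compact hyperbolic surface of complexity $m$ with non-empty geodesic boundary has at most $me^{L+6}$ primitive non-simple closed geodesics of length at most $L$. Each of them is longer than $1$.
\end{lemma}

\begin{proof}
The double of the surface has genus $m+1$. By \cite[Lemma 6.6.4]{Bus92}, it has at most $me^{L+6}$ closed geodesics of length at most $L$ which are not iterates of geodesics of length at most $2\arcsinh1$. Primitive geodesics of length at most $2\arcsinh1$ are simple \cite[Theorem 4.1.6]{Bus92}.
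\end{proof}

\section{Weil--Petersson volumes}\label{sec-vol}

By \cite{Mir07a,Mir07b}, the volumes are polynomials
\begin{equation}\label{volpoly}
V_{g,n}(x)=\sum_{d\in\Z_{\ge0}^n}[\tau_d]_{g,n}\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}.
\end{equation}
The brackets $[\tau_d]_{g,n}=[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}$ are symmetric in $d$. They vanish when $|d|=\sum d_i>3g-3+n$. We also set them to zero when an exponent is negative or $2g-2+n\le0$. For integers $m\ge1$ put
\[\omega(m)=\frac{(4\pi^2)^m(m-1)!}{\sqrt m}.\]

\begin{lemma}\label{volbound}
Uniformly in all parameters,
\begin{enumerate}
\item $0\le[\tau_d]_{g,n}\le V_{g,n}$ and $V_{g,n}(x)\le e^{|x|/2}V_{g,n}$;
\item $V_{g,n}\prec\omega(2g-2+n)$ and $V_g\asymp\omega(2g-2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is in \cite[Lemma 3.2]{Mir13}. By \cite[Theorem 1.2]{MZ15}, $V_{g,n}\asymp\omega(2g-2+n)$ for $n\le3$. The same lemma of \cite{Mir13} gives $V_{g,n}\le V_{g+1,n-2}$ for $n\ge4$, which reduces (2) to $n\le3$. This argument is from \cite{NWX23}.
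\end{proof}

Products of volumes are controlled by the next lemma. All $p,q,m_i$ in it are positive integers.

\begin{lemma}\label{conv}
Let $R\ge1$ be an integer.
\begin{enumerate}
\item For $r\ge3$, $\displaystyle\sum_{p+q=r;\ p,q>R}\omega(p)\omega(q)\le2\Big(\frac R{r-2}\Big)^R\omega(r)$.
\item For $M\ge4R$ and $k\ge2$,
\[\sum_{m_1+\dots+m_k=M;\ \max m_i<M-R}\ \prod_{i=1}^k\omega(m_i)\le4^k\Big(\frac{2R}M\Big)^R\omega(M).\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $p+q=r$, then
\[\frac{\omega(p)\omega(q)}{\omega(r)}=\sqrt{\frac1p+\frac1q}\cdot\frac1{(r-1)\binom{r-2}{p-1}}.\]
There are at most $r-1$ terms, and $\binom{r-2}{p-1}\ge\binom{r-2}R\ge(\frac{r-2}R)^R$ when $p,q>R$. This proves (1). The same identity gives $\sum_{p+q=r}\omega(p)\omega(q)\le2\omega(r)$, and by induction
\begin{equation}\label{kfold}
\sum_{m_1+\dots+m_k=r}\ \prod_i\omega(m_i)\le2^{k-1}\omega(r).
\end{equation}

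For (2), split the $m_i$ into two groups whose sums both exceed $R$; a similar grouping appears in \cite{HHMTWZ26}. If some $m_i>R$, take it alone as one group. Otherwise some partial sum lies in $(R,2R]$, and we take it as one group. There are at most $2^k$ groupings. Apply \eqref{kfold} to each group and then apply (1).
\end{proof}

\section{Selberg's trace formula}\label{sec-trace}

\subsection{The formula}
For $L\ge1$, let $\mathcal B_L$ be the space of even entire functions $\psi$ such that $(1+|z|)^3e^{-L|\operatorname{Im}z|}\,\psi(z)$ is bounded on $\C$. For $\psi\in\mathcal B_L$ put
\[H(r)=\psi\Big(\sqrt{r^2+\tfrac14}\Big),\qquad\phi(x)=\frac1{2\pi}\int_\R H(r)e^{irx}\,dr.\]
Since $|\operatorname{Im}\sqrt{r^2+1/4}|\le|\operatorname{Im}r|$, we have $H\in\mathcal B_L$. By the Paley--Wiener theorem, the even continuous function $\phi$ is supported in $[-L,L]$. The function $H$ is admissible in Selberg's trace formula \cite{Sel56,Hej76}, which reads
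\begin{equation}\label{selberg}
\Tr_X\psi=s\,\nu_0(\psi)+\sum_{\gamma\in\mathcal P(X)}F(\ell_\gamma(X)),
\end{equation}
where
\[\nu_0(\psi)=\int_\R\psi\Big(\sqrt{r^2+\tfrac14}\Big)\,r\tanh(\pi r)\,dr,\qquad F(\ell)=\sum_{k\ge1}\frac{\ell\,\phi(k\ell)}{\sinh(k\ell/2)}.\]
Both orientations of $\gamma$ are included in $F$. Since $\sinh y\ge y$,
\begin{equation}\label{Fbound}
|F(\ell)|\le2\|\phi\|_\infty\,\frac L\ell\,\mathbf 1_{\ell\le L}.
\end{equation}
We use the notations $\Tr_X\psi$ and $\nu_0(\psi)$ also for functions $\psi$ on $\R$ which are not in $\mathcal B_L$.

As in \cite{HMT25}, the second coefficient in our expansion will be
\[\nu_1(\psi)=\frac12\int_0^\infty F(\ell)\Big(\frac{\sinh(\ell/2)}{\ell/2}\Big)^2\ell\,d\ell.\]

\begin{lemma}\label{nu1}
For $\psi\in\mathcal B_L$ we have $|\nu_1(\psi)-\psi(0)|\prec L\int_\R|H(r)|\,dr$.
\end{lemma}

\begin{proof}
We have $\psi(0)=H(i/2)=\int_0^\infty2\cosh(x/2)\phi(x)\,dx$. Substituting $x=k\ell$ in the $k$-th term of $F$ gives $\nu_1(\psi)-\psi(0)=\int_0^L\phi(x)b(x)\,dx$, with
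\[b(x)=-2e^{-x/2}+\sum_{k\ge2}\frac{2\sinh^2(x/2k)}{k\sinh(x/2)}.\]
By convexity, $\sinh(x/2k)\le\frac2k\sinh(x/4)$ for $k\ge2$. So the $k$-th term is at most $4k^{-3}\tanh(x/4)$, and $b$ is bounded.
\end{proof}

\subsection{Choice of weights}
For $L\ge1$ and $u\in\R$ define
\[w_L(u)=\Big(1+L\max\{|u|-\tfrac12,0\}\Big)^{-3},\qquad Q(L,g)=\frac1s\,\E\Tr_Xw_L.\]
Thus $Q(L,g)$ is a smoothed, normalized count of the eigenvalues below $\frac14+\frac1L$. Both $w_L$ and $Q(L,g)$ are non-increasing in $L$.

Let $\rho$ be an even function whose Fourier transform lies in $C_c^\infty((-1,1))$, and put $\rho_L(u)=L\rho(Lu)$. Then $(1+|z|)^5e^{-L|\operatorname{Im}z|}\rho_L(z)$ is bounded on $\C$. Using $1+|z|\le(1+|z-v|)(1+|v|)$, we get
\begin{equation}\label{convB}
f*\rho_L\in\mathcal B_L\quad\text{for every even continuous $f$ with $|f|\le w_1$}.
\end{equation}

\begin{lemma}\label{weights}
For $L\ge1$ and $g\ge2$,
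\begin{enumerate}
\item $\nu_0(w_L)\prec L^{-3/2}$;
\item there is $\psi_L\in\mathcal B_L$ with $w_L\le\psi_L\prec w_L$ on $\R$;
\item $Q(L,g)\prec1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\ge0$, both $\sqrt{r^2+1/4}-\frac12$ and $r\tanh(\pi r)$ are $\asymp\min\{r^2,r\}$. Hence
\[\nu_0(w_L)\prec\int_0^1\frac{r^2\,dr}{(1+Lr^2)^3}+\int_1^\infty\frac{r\,dr}{(Lr)^3}\prec L^{-3/2}.\]

For (2), fix $\rho\ge0$ as above with integral $1$. The ratio $w_L(u-v)/w_L(u)$ lies between $(1+L|v|)^{-3}$ and $(1+L|v|)^3$. So $w_L*\rho_L\asymp w_L$, and we let $\psi_L$ be a fixed multiple of $w_L*\rho_L$.

For (3), apply \eqref{selberg} and \eqref{Fbound} to $\psi_1$. This gives $\Tr_Xw_L\prec s+\sum_{\ell_\gamma\le1}1/\ell_\gamma$, where the sum is over primitive, hence simple, geodesics. The sum has bounded expectation by \cite[p.~292]{Mir13}.
\end{proof}

\section{Averaging the geodesic terms}\label{sec-geo}

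In this section we deduce the following statement from Theorem \ref{key}.

\begin{theorem}\label{poly}
There is a universal constant $C_0\geq1$ such that the following holds. For every $L\ge1$ and $\psi\in\mathcal B_L$ with $|\psi|\le w_1$ on $\R$, there is a polynomial $P$ of degree at most $C_0L$ such that $P(0)=\nu_1(\psi)$, $|P|\prec e^{7L}$ on $[0,\frac1{C_0L}]$, and
\[\left|\E\Tr_X\psi-s\,\nu_0(\psi)-P(1/s)\right|\prec\frac{e^{-L}}s\qquad\text{whenever }s\ge C_0L.\]
\end{theorem}

Fix $L$ and $\psi$ as in the theorem, so that $\|\phi\|_\infty\prec1$. Let $R\ge4L$ be an integer, to be chosen at the end of the section. Put $K=2R+3$ and assume $g\ge AK$, so that $M\ge2000R$. Until $R$ is chosen, no constant depends on it. Let $\Omega$ be the disc $|z|<\frac1{AK}$.

We split the sum over $\mathcal P(X)$ in \eqref{selberg} into three parts.
\begin{itemize}
\item Term II is the sum over the simple non-separating geodesics.
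\item Term III is the sum over the other geodesics $\gamma$ for which $X\setminus\Gamma(\gamma)$ has a component of complexity at least $M-R$.
\item Term IV is the sum over the remaining geodesics.
\end{itemize}

\subsection{The average of Term II}

\begin{proposition}\label{II}
There is a holomorphic function $\Psi_{\rm II}$ on $\Omega$, independent of $g$, such that $\Psi_{\rm II}(0)=\nu_1(\psi)$, $|\Psi_{\rm II}|\prec e^{3L}$, and $|\E[{\rm II}]-\Psi_{\rm II}(t)|\prec te^{3L-K/3}$.
\end{proposition}

\begin{proof}
By Theorem \ref{int}(1),
\[\E[{\rm II}]=\frac12\int_0^LF(\ell)\frac{V_{g-1,2}(\ell,\ell)}{V_g}\,\ell\,d\ell.\]
Set $\Psi_{\rm II}(z)=\frac12\int_0^LF(\ell)\,v_{1,2}(z,(\ell,\ell))\,\ell\,d\ell$. The claims follow from Theorem \ref{key}, since $\int_0^L|F(\ell)|e^{2\ell}\ell\,d\ell\prec e^{3L}$ by \eqref{Fbound}.
\end{proof}

\subsection{The average of Term III}

\begin{proposition}\label{III}
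There is a holomorphic function $\Psi_{\rm III}$ on $\Omega$, independent of $g$, such that $\Psi_{\rm III}(0)=0$, $|\Psi_{\rm III}|\prec e^{7L}$, and $|\E[{\rm III}]-\Psi_{\rm III}(t)|\prec te^{7L-K/3}$.
\end{proposition}

\begin{proof}
Let $\gamma$ contribute to Term III. The component $Z$ of $X\setminus\Gamma(\gamma)$ of complexity at least $M-R$ is unique, because $M-R>M/2$. Put $Y=X\setminus Z$.

If $\gamma$ is simple, then $Y$ is the smaller side of $\gamma$. If $\gamma$ is non-simple, then $Z$ is not the interior of $X(\gamma)$, by \eqref{fill}. In this case every curve of $\Gamma(\gamma)$ has $X(\gamma)$ on at least one side, and every other component is attached to $X(\gamma)$. So in both cases $Y$ is a connected embedded subsurface with geodesic boundary and connected complement, and
\[1\le|\chi(Y)|\le R,\qquad\gamma\subset Y,\qquad\partial Y\subset\Gamma(\gamma).\]
Conversely, let $(Y,\gamma)$ be any pair with these properties. Then $\Gamma(\gamma)\subset Y$, so $X\setminus Y$ is a component of $X\setminus\Gamma(\gamma)$. Moreover $\gamma$ is not a simple non-separating curve, since $\partial Y$ separates. Therefore
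\[{\rm III}=\sum_Y\Phi(Y),\qquad\Phi(Y)=\sum_{\gamma\subset Y\text{ primitive};\ \partial Y\subset\Gamma(\gamma)}F(\ell_\gamma),\]
where $Y$ runs over the connected subsurfaces with geodesic boundary, connected complement and complexity between $1$ and $R$. The quantity $\Phi(Y)$ depends only on the isometry class of $Y$.

Let $Y\in\M_{h,n}(x)$ and $m=2h-2+n$. A simple geodesic occurs in $\Phi(Y)$ only if $n=1$ and it is the boundary of $Y$. By \eqref{fill}, \eqref{Fbound} and Lemma \ref{count},
\[|\Phi(Y)|\prec\Big(Lme^L+\mathbf 1_{n=1}\frac L{x_1}\Big)\mathbf 1_{|x|\le2L}.\]
Put $\mu_{h,n}(x)=\frac{x_1\cdots x_n}{n!}\int_{\M_{h,n}(x)}\Phi(Y)\,dY$, which does not depend on $g$. Lemma \ref{volbound} and \eqref{simplex} give
\begin{equation}\label{mass}
\int_{\R_{\ge0}^n}|\mu_{h,n}(x)|\,e^{|x|}\,dx\prec m\,\omega(m)\,e^{7L}.
\end{equation}
By Theorem \ref{int}(2), with $j=h+n-1$,
\[\E[{\rm III}]=\sum_{(h,n);\ n\geq1,\ 1\le m\le R}\int_{\R_{\ge0}^n}\mu_{h,n}(x)\frac{V_{g-j,n}(x)}{V_g}\,dx.\]
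Here $2j-n=m$ and $j+n\le2m+3\le K$. We define
\[\Psi_{\rm III}(z)=\sum_{(h,n);\ n\geq1,\ 1\le m\le R}z^m\int_{\R_{\ge0}^n}\mu_{h,n}(x)\,v_{j,n}(z,x)\,dx.\]
For each $m$ there are at most $m+2$ pairs $(h,n)$. Also $\omega(m)\le(4\pi^2R)^m$ for $m\leq R$, and $R|z|\le\frac1{2000}$ on $\Omega$. Hence
\[\sum_{m=1}^R(m+2)\,m\,\omega(m)\,2^{2m+3}|z|^m\prec\sum_{m\ge1}m^2\Big(\frac{16\pi^2}{2000}\Big)^m\prec1.\]
Both estimates now follow from \eqref{mass} and Theorem \ref{key}.
\end{proof}

\subsection{An upper bound for Term IV}

\begin{proposition}\label{IV}
We have $\E|{\rm IV}|\prec te^{CL-R}$.
\end{proposition}

\begin{proof}
A simple geodesic in Term IV separates $X$ into two pieces of complexities $p,q<M-R$. By Theorem \ref{int}(1), \eqref{Fbound} and Lemmas \ref{volbound} and \ref{conv}, these geodesics contribute $\prec L^2e^L(2R/M)^R$.

Now let $\gamma$ be a non-simple geodesic in Term IV with $\ell_\gamma\le L$. Let $m_0\le L$ be the complexity of $X(\gamma)$, and let $n_0$ be the number of curves of $\Gamma(\gamma)$ having $X(\gamma)$ on both sides. Let the other components of $X\setminus\Gamma(\gamma)$ have complexities $m_1,\dots,m_k$ and $n_1,\dots,n_k\ge1$ boundary curves. Then $k\ge1$ and
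\[2n_0+n_1+\dots+n_k\le L+2,\qquad m_0+\dots+m_k=M,\qquad\max_im_i<M-R.\]
These numbers determine the mapping class group orbit of $\Gamma(\gamma)$. There are at most $e^{CL}$ choices for $(k,n_0,\dots,n_k)$.

Given $\Gamma(\gamma)$, there are at most $L+3$ choices for $X(\gamma)$. Given $X(\gamma)$, the sum of $|F(\ell_\gamma)|$ is $\prec L^2e^L$, by Lemma \ref{count} and \eqref{Fbound}. Finally, consider one orbit. By Theorem \ref{int}(1), Lemma \ref{volbound} and \eqref{simplex}, the expected number of its multicurves of total length at most $2L$ is at most
\[e^{2L}\cdot e^{2L}\cdot C^{k+1}\,\frac{\omega(m_0)\cdots\omega(m_k)}{\omega(M)}.\]
Summing over $(m_0,\dots,m_k)$ by Lemma \ref{conv}(2), and using $k\le L+2$, we obtain
\[\E|{\rm IV}|\prec e^{CL}\Big(\frac{2R}M\Big)^R\le e^{CL}\,\frac{2R}M\,1000^{1-R}\prec te^{CL-R}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
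Put $\Psi=\Psi_{\rm II}+\Psi_{\rm III}$. Take $R=\lceil C_1L\rceil$, with $C_1\ge4$ a sufficiently large universal constant. Then $K\asymp L$, and the three propositions give
\[|\E\Tr_X\psi-s\,\nu_0(\psi)-\Psi(t)|\prec te^{-L}\qquad(g\ge AK).\]
Let $\Psi_*$ be the Taylor polynomial of $\Psi$ at $0$ of degree $\lceil9L\rceil$. For $|z|\le\frac1{4AK}$, Cauchy's estimates give
\[|\Psi(z)-\Psi_*(z)|\prec e^{7L}\,AK|z|\,4^{-9L}\prec|z|e^{-L}.\]
So $P(z)=\Psi_*(z/8\pi^2)$ has the required properties when $C_0$ is large enough.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{main-2}}\label{sec-main}

\subsection{A weighted interpolation lemma}
Chen, Garza-Vargas and van Handel \cite{CGvH} showed that a polynomial of degree $D$ is controlled on an interval $[0,c/D]$ by its values at the reciprocals of integers. We need a variant in which these values may grow away from $0$.

\begin{lemma}\label{interp}
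Let $D\ge1$ be an integer and $0<a\le\frac1{6D}$. Let $p$ be a polynomial of degree at most $D$ such that $|p|\le B'$ on $[0,a]$ and
\[|p(1/k)|\le B\Big(1+\frac{D^2}{ak}\Big)\qquad\text{for all integers }k\ge1/a.\]
Then $|p(z)|\prec B+2^{-D}B'$ for all $z\in\C$ with $|z|\le\frac a{16D^2}$.
\end{lemma}

\begin{proof}
Write $z=a\sin^2(\theta/2)$ and define
\[q(\theta)=\Big(\frac{\sin(D\theta/2)}{D\sin(\theta/2)}\Big)^2\cos^{2D}(\theta/2),\qquad\Theta(\theta)=p(z)\,q(\theta).\]
Then $\Theta$ is an even trigonometric polynomial of degree at most $3D$. For real $\theta$,
\[0\le q(\theta)\le\min\Big\{1,\frac a{D^2z}\Big\}\Big(1-\frac za\Big)^D.\]
Hence $|\Theta|\le2B$ at the points $z=1/k\leq a$, and by continuity also at $z=0$. For $z\ge a/2$ we have $|\Theta|\le2^{-D}B'$.

Let $S=\max_\R|\Theta|$ be attained at $\theta_*\in[0,\pi]$, corresponding to $z_*$. Suppose that $0<z_*<a/2$, and put $k=\lceil1/z_*\rceil$. Then $0\le z_*-1/k\le z_*^2$. On $[0,a/2]$ we have $dz/d\theta=\sqrt{z(a-z)}\ge\sqrt{az/2}$. So the angle corresponding to $1/k$ differs from $\theta_*$ by at most
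\[2\sqrt{2/a}\,\big(\sqrt{z_*}-\sqrt{1/k}\big)\le2\sqrt{2/a}\;z_*^{3/2}\le a.\]
Bernstein's inequality $|\Theta'|\le3DS$ gives $S\le2B+3DaS\le2B+S/2$. In all cases, therefore, $S\le4B+2^{-D}B'$.

For complex $\theta$ we have $|\Theta(\theta)|\le Se^{3D|\operatorname{Im}\theta|}$. If $|\theta|\le1/D$, then $|q(\theta)|\ge c$, because $|\sin(y)/y-1|\le\frac1{20}$ for $|y|\le\frac12$ and $|\cos(\theta/2)-1|\le\frac1{7D}$. Every $z$ with $|z|\le\frac a{16D^2}$ equals $a\sin^2(\theta/2)$ for some $|\theta|\le1/D$. The lemma follows.
\end{proof}

\subsection{A two-term expansion}

\begin{proposition}\label{master}
Let $L\ge1$ and $B\ge1$, and suppose that
\begin{equation}\label{hyp}
Q(L,g)\le B\big(L^{-3/2}+s^{-1/2}\big)\qquad\text{for all }g\ge2.
\end{equation}
Then for every $\psi\in\mathcal B_L$ with $|\psi|\le w_L$ on $\R$, and all $g\ge2$,
\[\left|\E\Tr_X\psi-s\,\nu_0(\psi)-\nu_1(\psi)\right|\prec\frac{B\,L^{9/2}}s.\]
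\end{proposition}

\begin{proof}
Take $P$ from Theorem \ref{poly}, and put $p(z)=\nu_0(\psi)+zP(z)$. For integers $s\ge C_0L$, Theorem \ref{poly} and \eqref{hyp} give
\[|p(1/s)|\prec Q(L,s+1)+e^{-L}\prec BL^{-3/2}\Big(1+\frac{L^3}s\Big).\]
We apply Lemma \ref{interp} with $D=\lceil(C_0+12)L\rceil$, $a=\frac1{6D}$ and $B'\prec e^{7L}$. Since $D^2/a\asymp L^3$ and $2^{-D}e^{7L}\le e^{-L}$, we find
\[|p(z)|\prec BL^{-3/2}\qquad\text{for }|z|\le z_0:=\frac1{96D^3}.\]
Note that $z_0\asymp L^{-3}$.

Suppose first that $s\ge2/z_0$. Then $s\geq C_0L$, and Cauchy's estimates give
\[\Big|p(1/s)-\nu_0(\psi)-\frac{\nu_1(\psi)}s\Big|\prec BL^{-3/2}\Big(\frac{L^3}s\Big)^2.\]
Multiplying by $s$ and using Theorem \ref{poly} proves the claim.

If $s<2/z_0$, then each of $|\E\Tr_X\psi|$, $s|\nu_0(\psi)|$ and $|\nu_1(\psi)|$ is $\prec BL^{3/2}$, by \eqref{hyp}, Lemma \ref{weights}(1) and Lemma \ref{nu1} respectively. In this range $L^{3/2}\prec L^{9/2}/s$, so the claim holds again.
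\end{proof}

\subsection{Endgame for Theorem \ref{main-2}}
We now show that the hypothesis \eqref{hyp} improves itself.

\begin{proposition}\label{boot}
There is a universal constant $B\geq1$ for which \eqref{hyp} holds for all $L\ge1$.
\end{proposition}

\begin{proof}
Fix $L_*\ge1$. Let $B$ be the least number $\geq1$ such that \eqref{hyp} holds for all $1\le L\le L_*$. It is finite by Lemma \ref{weights}(3), and we bound it independently of $L_*$.

Apply Proposition \ref{master} to a fixed multiple of $\psi_L$. Together with Lemmas \ref{nu1} and \ref{weights}, this gives
\begin{equation}\label{Qbound}
Q(L,g)\prec L^{-3/2}+\frac Ls+\frac{BL^{9/2}}{s^2}\qquad(1\le L\le L_*,\ g\ge2).
\end{equation}
Let $N\ge1$ be a parameter. There are three cases.
\begin{itemize}
\item If $s\ge NL^3$, then \eqref{Qbound} gives $Q(L,g)\prec(1+BN^{-2})L^{-3/2}$.
\item If $N\le s<NL^3$, put $L'=(s/N)^{1/3}\in[1,L]$. The first case applies to $L'$, so
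\[Q(L,g)\le Q(L',g)\prec(1+BN^{-2})N^{1/2}s^{-1/2}.\]
\item If $s<N$, then $Q(L,g)\prec1\le N^{1/2}s^{-1/2}$.
\end{itemize}
By the minimality of $B$, we get $B\le C(N^{1/2}+BN^{-3/2})$, with $C$ independent of $N$ and $L_*$. Choosing $N$ so that $CN^{-3/2}\le\frac12$ gives $B\le2CN^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Let $0<\delta\le1$. If $\lambda\le\frac14+\delta$, then $\sqrt\lambda\le\frac12+\delta$, and so $w_{1/\delta}(\sqrt\lambda)\ge\frac18$. By Proposition \ref{boot}, the expected number of such eigenvalues is at most
\[8s\,Q(1/\delta,g)\prec s\,\delta^{3/2}+\sqrt s.\]
The case $\delta=0$ follows by letting $\delta\to0$.
\end{proof}

\subsection{Endgame for Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an even smooth function $f:\R\to[0,1]$ with $f(u)=1$ for $|u|\le\frac12-\eps$, $f(u)=0$ for $|u|\ge\frac12-\frac\eps2$, and $|f^{(5)}|\prec\eps^{-5}$. Since $\sqrt{1/4-\eps}\le\frac12-\eps$ and $f(0)=1$,
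\begin{equation}\label{cut}
\#\{j\ge1;\ \lambda_j(X)\le\tfrac14-\eps\}\le\Tr_Xf-1.
\end{equation}

Fix an even function $\rho$ whose Fourier transform lies in $C_c^\infty((-1,1))$ and equals $1$ near $0$. For $i\ge0$ put $L_i=2^i/\eps$ and $f_i=f*\rho_{L_i}$. Then $f_i\in\mathcal B_{L_i}$ by \eqref{convB}. We claim that
\begin{equation}\label{approx}
|f_i-f|\prec2^{-5i}w_{L_i}\quad\text{on }\R.
\end{equation}
For $|u|\le\frac12$ this follows from Taylor's formula, because $\rho$ has integral $1$ and all its higher moments vanish. For $|u|>\frac12$ we have $f(u)=0$, and the rapid decay of $\rho$ gives
\[|f_i(u)|\prec\Big(1+L_i\big(|u|-\tfrac12+\tfrac\eps2\big)\Big)^{-8}\prec2^{-5i}w_{L_i}(u).\]

Put $f_{-1}=0$. We have $f\le w_{L_0}$, and $w_{L_{i-1}}\le8w_{L_i}$ for $i\geq1$. So for every $i\ge0$, the function $f_i-f_{i-1}\in\mathcal B_{L_i}$ satisfies $|f_i-f_{i-1}|\prec2^{-5i}w_{L_i}$. Propositions \ref{master} and \ref{boot} and linearity give, for all $k\ge0$,
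\begin{equation}\label{dyadic}
\left|\E\Tr_Xf_k-s\,\nu_0(f_k)-\nu_1(f_k)\right|\prec\sum_{i\ge0}2^{-5i}\,\frac{L_i^{9/2}}s\prec\frac1{\eps^{9/2}s}.
\end{equation}

Let $k\to\infty$, with $g$ and $\eps$ fixed. By \eqref{approx} and Lemma \ref{weights}, $\E\Tr_Xf_k\to\E\Tr_Xf$ and $\nu_0(f_k)\to\nu_0(f)=0$. Since $f$ vanishes on $[\frac12,\infty)$, Lemma \ref{nu1} and \eqref{approx} give $|\nu_1(f_k)-f_k(0)|\prec L_k2^{-5k}$. Hence $\nu_1(f_k)\to f(0)=1$, and \eqref{dyadic} becomes
\[\left|\E\Tr_Xf-1\right|\prec\eps^{-9/2}g^{-1}.\]
Together with \eqref{cut} and Markov's inequality, this proves the first assertion. The second follows by taking $\eps=\min\{\xi(g)g^{-2/9},\frac18\}$.
\end{proof}

\section{A new expansion for Weil--Petersson volumes}\label{sec-key}

It remains to prove Theorem \ref{key}.

\medskip
\noindent\textbf{Strategy of the proof of Theorem \ref{key}.}
We divide all brackets by the same number $V_g$ and rescale them by powers of $t$. Three known recursions then describe the effect of raising an exponent, adding a puncture, and removing a handle. The quadratic terms in these recursions become linear, because the factor coming from the piece of small complexity does not depend on $g$. The terms in which both pieces are large are exponentially small. We obtain an equation $U=\mathbf 1+T(t)U+\text{error}$, where $T$ is holomorphic and has norm $O(Kt)$, and we solve it by a Neumann series.

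\subsection{Three recursions}
The following relations are collected in \cite{MZ15}; see also \cite[Section 3]{Mir13}. The first is Mirzakhani's recursion \cite{Mir07a}, the second is the dilaton equation of \cite{DN09}, and the third is a case of the KdV-type relation in \cite{LX09}. Put
\[\eta_l=(1-2^{1-2l})\zeta(2l),\qquad\beta_l=\frac{2(-1)^{l-1}\,l\,\pi^{2l}}{(2l+1)!}.\]

\begin{theorem}\label{rec}
Let $G\ge3$.
\begin{enumerate}
\item For $n\ge1$ and $d\in\Z_{\ge0}^n$,
\[[\tau_d]_{G,n}=\sum_{l\ge0}\eta_l\,\big(\mathsf A_{d_1+l}+\mathsf B_{d_1+l}+\mathsf C_{d_1+l}\big),\]
where, writing $\tau_I=\prod_{i\in I}\tau_{d_i}$ and $I_0=\{2,\dots,n\}$,
\begin{align*}
\mathsf A_k&=8\sum_{i\in I_0}(2d_i+1)\,[\tau_{k+d_i-1}\tau_{I_0\setminus\{i\}}]_{G,n-1},\\
\mathsf B_k&=16\sum_{k_1+k_2=k-2}[\tau_{k_1}\tau_{k_2}\tau_{I_0}]_{G-1,n+1},\\
\mathsf C_k&=16\sum_{k_1+k_2=k-2}\ \sum_{\substack{g_1+g_2=G\\I\sqcup J=I_0}}[\tau_{k_1}\tau_I]_{g_1,|I|+1}\,[\tau_{k_2}\tau_J]_{g_2,|J|+1}.
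\end{align*}
\item For $n\ge0$, $\displaystyle4\pi^2(2G-2+n)V_{G,n}=\sum_{l\ge1}\beta_l\,[\tau_l\tau_0^n]_{G,n+1}$.
\item $\displaystyle[\tau_0\tau_1]_{G,2}=V_{G-1,4}+6\sum_{g_1+g_2=G;\ g_1,g_2\ge1}V_{g_1,2}V_{g_2,2}$.
\end{enumerate}
\end{theorem}

Differentiating $\sin(y)/y$ at $y=\pi$ shows that $\sum_{l\geq1}\beta_l=1$. For $l\ge1$ we have $\eta_l=1-4^{-l}+9^{-l}-\cdots$. So, with $\eta_{-1}=0$,
\begin{equation}\label{eta}
|\eta_l-\eta_{l-1}|\prec4^{-l}\qquad(l\geq0).
\end{equation}

\subsection{Normalized brackets}
Fix $K\ge10$. In this section $g$ ranges over the integers with $M\ge1000K$. Then $t$ lies in the disc $\mathbb D=\{|z|<\frac1{1000K}\}$.

An \emph{index} is a pair $\ba=(j,d)$ with $j\ge0$, $d\in\Z_{\ge0}^n$, $n\ge0$ and $2j+n\le4K$. Its \emph{weight} is $\wt\ba=j+n+|d|$. We put
\[U(\ba)=U(j,d)=t^{\,n-2j}\,\frac{[\tau_d]_{g-j,n}}{V_g}.\]
For $n=0$ we write $d=\emptyset$, and the bracket is $V_{g-j}$. In particular $U(0,\emptyset)=1$.

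\begin{lemma}\label{apriori}
\begin{enumerate}
\item If $\wt\ba>K$, then $0\le U(\ba)\prec e^{-K/2}2^{\wt\ba}$.
\item If $|k|\le4K$ and $r\in\{M+k-1,M+k\}$, then
\[\frac{t^k}{V_g}\sum_{p+q=r;\ p,q>K}\omega(p)\omega(q)\prec te^{-K/2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $|k|\le4K\le M/250$, Lemma \ref{volbound} gives
\[\frac{t^k\,\omega(M+k)}{V_g}\prec\frac{(M+k-1)!}{M^k\,(M-1)!}\le\Big(1-\frac{4K}M\Big)^{-4K}\le e^{K/60}.\]
Taking $k=n-2j$ shows that $U(\ba)\prec e^{K/60}$, and (1) follows because $\log2-\frac1{60}>\frac12$. For (2), note that $\omega(r)\prec\omega(M+k)$ and $r-2\ge M/2$. By Lemma \ref{conv}(1), the left side is
\[\prec e^{K/60}\Big(\frac{2K}M\Big)^K\le e^{K/60}\,\frac{2K}M\,500^{1-K}\prec te^{-K/2}.\qedhere\]
\end{proof}

Let $\mathcal I$ be the finite set of indices of weight at most $K$. Let $E=\C^{\mathcal I}$, with norm
\[\|u\|=\max_{\ba\in\mathcal I}2^{-\wt\ba}|u(\ba)|,\]
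and give the dual space $E^*$ the dual norm. For each $g$, the restriction of $U$ to $\mathcal I$ is a vector in $E$, which we also denote by $U$.

\begin{def*}
A function $y$ of $g$ is \emph{small of size $\sigma$} if there is a holomorphic map $\Lambda:\mathbb D\to E^*$, independent of $g$, such that for all $z\in\mathbb D$ and all $g$ in our range,
\[\|\Lambda(z)\|\le\sigma K|z|\qquad\text{and}\qquad|y(g)-\Lambda(t)U|\le\sigma Kte^{-K/2}.\]
We write $y\lessdot\sigma$ if $y$ is small of size $C\sigma$ for a universal constant $C$.
\end{def*}

We use three rules.
\begin{enumerate}
\item[(a)] If $y_i$ is small of size $\sigma_i$ and the constants $c_i$ do not depend on $g$, then $\sum c_iy_i$ is small of size $\sum|c_i|\sigma_i$. This holds also for infinite sums, provided the last series converges.
\item[(b)] If $|y|\prec\sigma te^{-K/2}$, then $y\lessdot\sigma/K$. To see this, take $\Lambda=0$.
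\item[(c)] For every index $\ba$ and integer $k\ge1$, we have $t^kU(\ba)\lessdot1000^{1-k}K^{-k}2^{\wt\ba}$. Indeed $|z|^k\le1000^{1-k}K^{-k}\cdot K|z|$ on $\mathbb D$. If $\ba\in\mathcal I$, take $\Lambda(z)u=z^ku(\ba)$. Otherwise take $\Lambda=0$ and use Lemma \ref{apriori}(1).
\end{enumerate}

\subsection{Three elementary moves}

\begin{lemma}[raising the exponents]\label{move1}
If $j+n\le K+4$, then for every $d\in\Z_{\geq0}^n$,
\[U(j,d)-U(j,0^n)\lessdot\Big(1+\frac{|d|}K\Big)2^{j+n+|d|}.\]
\end{lemma}

\begin{proof}
Let $n\ge1$, $\ba=(j,d)$ and $e_1=(1,0,\dots,0)$. It suffices to prove
\begin{equation}\label{step}
U(j,d)-U(j,d+e_1)\lessdot\Big(1+\frac{|d|}K\Big)2^{\wt\ba}.
\end{equation}
Indeed, by symmetry this applies to each coordinate, and along an increasing path from $0^n$ to $d$ the sizes are dominated by a geometric series.

Put $G=g-j$. The quantities $\mathsf A_k,\mathsf B_k,\mathsf C_k$ do not involve $d_1$. So Theorem \ref{rec}(1) gives
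\begin{equation}\label{diff}
U(j,d)-U(j,d+e_1)=\sum_{l\ge0}(\eta_l-\eta_{l-1})\,\frac{t^{\,n-2j}}{V_g}\big(\mathsf A_{d_1+l}+\mathsf B_{d_1+l}+\mathsf C_{d_1+l}\big).
\end{equation}
We fix $l$ and consider the three terms, each multiplied by $t^{n-2j}/V_g$. Every pair $(j',d')$ appearing below, with $d'$ of length $n'$, satisfies $2j'+n'\le3K+9\le4K$. So it is an index.

\emph{The term $\mathsf A$.} It is a combination of quantities $tU(\ba')$ with $\wt{\ba'}=\wt\ba+l-2$. The coefficients add up to at most $8(2|d|+n)$. By (c), it is $\lessdot(1+|d|/K)2^{\wt\ba+l}$.

\emph{The term $\mathsf B$.} It is a sum of at most $d_1+l$ quantities $16\,tU(\ba')$ with $\wt{\ba'}=\wt\ba+l$. By (c), it is $\lessdot K^{-1}(|d|+l)2^{\wt\ba+l}$.

\emph{The term $\mathsf C$.} Let $p=2g_1-1+|I|$ and $q=2g_2-1+|J|$ be the complexities of the two pieces. Then $p+q=M+n-2j-1>2K$.

Consider first the summands with $1\le p\le K$. Up to the factor $16$, such a summand is
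\[[\tau_{k_1}\tau_I]_{g_1,|I|+1}\cdot t^{\,p+1}\,U(\ba'),\qquad\ba'=\big(j+g_1,(k_2,d_J)\big).\]
Neither the range of $(g_1,I,k_1)$ nor the first factor depends on $g$, and the first factor is $\prec(4\pi^2)^pp!$ by Lemma \ref{volbound}. Since $k_2=d_1+l-2-k_1$ and $g_1\le p$, we have $\wt{\ba'}\le\wt\ba+l+p-k_1$. Given $p$, the set $I$ determines $g_1$ and has at most $p+1$ elements. As $n\leq 2K$, the number of choices for $I$ is at most
\[\sum_{i\le p+1}\binom{2K}i\le\Big(\frac{2eK}{p+1}\Big)^{p+1}.\]
By (a) and (c), the sum of these summands is
\[\lessdot\ 2^{\wt\ba+l}\sum_{k_1\ge0}2^{-k_1}\sum_{p=1}^K\Big(\frac{2eK}{p+1}\Big)^{p+1}\frac{(8\pi^2)^p\,p!}{1000^p\,K^{p+1}}\ \prec\ 2^{\wt\ba+l},\]
because $16e\pi^2<500$. The summands with $q\le K$ have the same sum, by symmetry.

It remains to treat the summands with $p,q>K$. Given $p$, there are at most $2^n$ choices for $(g_1,I)$ and at most $d_1+l$ choices for $(k_1,k_2)$. By Lemmas \ref{volbound} and \ref{apriori}(2), their sum is $\prec2^n(|d|+l)te^{-K/2}$. By (b), it is $\lessdot K^{-1}(|d|+l)2^{\wt\ba}$.

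Altogether, by \eqref{eta}, the $l$-th term of \eqref{diff} is $\lessdot(1+l)2^{-l}(1+|d|/K)2^{\wt\ba}$. Summing over $l$ gives \eqref{step}.
\end{proof}

\begin{lemma}[adding a puncture]\label{move2}
If $j+n\le K+3$, then
\[U(j,0^{n+1})-U(j,0^n)\lessdot2^{j+n}.\]
\end{lemma}

\begin{proof}
Multiply Theorem \ref{rec}(2), with $G=g-j$, by $t^{n+1-2j}/V_g$. Since $4\pi^2Mt=1$, we get
\[\big(1+4\pi^2(n-2j)t\big)\,U(j,0^n)=\sum_{l\ge1}\beta_l\,U\big(j,(l,0^n)\big).\]
As $\sum\beta_l=1$, the difference $U(j,0^{n+1})-U(j,0^n)$ equals
\[4\pi^2(n-2j)\,t\,U(j,0^n)+\sum_{l\ge1}\beta_l\Big(U(j,0^{n+1})-U\big(j,(l,0^n)\big)\Big).\]
The first term is $\lessdot2^{j+n}$ by (c), since $|n-2j|\le4K$. The series is $\lessdot2^{j+n}$ by Lemma \ref{move1}, since $\sum|\beta_l|(1+l)2^l<\infty$.
\end{proof}

\begin{lemma}[removing a handle]\label{move3}
If $j+1\le K$, then
\[U(j+1,\emptyset)-U(j,\emptyset)\lessdot2^j.\]
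\end{lemma}

\begin{proof}
Multiply Theorem \ref{rec}(3), with $G=g-j$, by $t^{2-2j}/V_g$. The two pieces have complexities $2g_1$ and $2g_2$, whose sum is $M+2-2j$. Lemmas \ref{volbound} and \ref{apriori}(2) bound the terms in which both exceed $K$, and we obtain
\[U\big(j,(0,1)\big)-U(j+1,0^4)=12\sum_{1\le h\le K/2}V_{h,2}\,t^{2h}\,U(j+h,0^2)+O\big(te^{-K/2}\big).\]
Here $V_{h,2}\prec(4\pi^2K)^{2h}$. By (a), (b) and (c), the right side is
\[\lessdot\ 1+2^j\sum_{h\ge1}2^h\Big(\frac{4\pi^2}{1000}\Big)^{2h}\ \prec\ 2^j.\]
On the other hand, Lemmas \ref{move1} and \ref{move2} give $U(j,(0,1))-U(j,\emptyset)\lessdot2^j$ and $U(j+1,0^4)-U(j+1,\emptyset)\lessdot2^j$. Combining the three relations proves the lemma.
\end{proof}

\subsection{The fixed point equation}

\begin{proof}[Proof of Theorem \ref{key}]
Let $\ba=(j,d)$ with $j+n\le K$ and $d$ arbitrary, and put $\sigma_\ba=(1+|d|/K)2^{\wt\ba}$. We pass from $(0,\emptyset)$ to $(j,\emptyset)$ by Lemma \ref{move3}, then to $(j,0^n)$ by Lemma \ref{move2}, and then to $(j,d)$ by Lemma \ref{move1}. Summing the geometric series of sizes gives $U(\ba)-1\lessdot\sigma_\ba$. Thus there are a universal constant $C_2$ and holomorphic maps $\Lambda_\ba:\mathbb D\to E^*$, independent of $g$, with
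\begin{equation}\label{system}
\|\Lambda_\ba(z)\|\le C_2\sigma_\ba K|z|,\qquad|U(\ba)-1-\Lambda_\ba(t)U|\le C_2\sigma_\ba Kte^{-K/2}.
\end{equation}

For $\ba\in\mathcal I$ we have $\sigma_\ba\le2\cdot2^{\wt\ba}$. So the operator $T(z)=(\Lambda_\ba(z))_{\ba\in\mathcal I}$ on $E$ satisfies
\[\|T(z)\|\le2C_2K|z|,\qquad\|U-\mathbf 1-T(t)U\|\le2C_2Kte^{-K/2},\]
where $\mathbf 1\in E$ is the constant vector, which has norm $1$. Take $A\ge\max\{1000,4C_2\}$. On the disc $|z|<\frac1{AK}$ we have $\|T(z)\|\le\frac12$. Hence
\[u(z)=\big(\mathrm{Id}-T(z)\big)^{-1}\mathbf 1\]
is holomorphic there, and $\|u(z)\|\le2$. If $g\ge AK$, then $M\ge1000K$ and $t$ lies in this disc, so
\[\|U-u(t)\|\le4C_2Kte^{-K/2}.\]

Now, for every $\ba$ with $j+n\le K$, put $u_\ba(z)=1+\Lambda_\ba(z)u(z)$. By \eqref{system} and the bounds on $u$,
\[u_\ba(0)=1,\qquad|u_\ba(z)|\prec\sigma_\ba,\qquad|U(\ba)-u_\ba(t)|\prec\sigma_\ba Kte^{-K/2}\prec\sigma_\ba te^{-K/3}.\]
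Finally, define
\[v_{j,n}(z,x)=\sum_{d\in\Z_{\ge0}^n}u_{(j,d)}(z)\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}.\]
We have $\sigma_{(j,d)}\le2^{j+n}4^{|d|}$ and
\[\sum_d4^{|d|}\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}=\prod_{i=1}^n\frac{\sinh x_i}{x_i}\le e^{|x|}.\]
So the series converges locally uniformly, and its value at $z=0$ is $\prod_i\frac{\sinh(x_i/2)}{x_i/2}$. Comparing it term by term with \eqref{volpoly} gives both estimates of the theorem, after enlarging $A$.
\end{proof}

\end{document}
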